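# The Gaiotto–Witten correspondence: twisted Bogomolny equations with knots, opers, and the Bethe equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaiotto and Witten's derivation of the Jones polynomial from the Kapustin–Witten equations rests on a conjectural classification of stationary solutions with parallel knots, at a generic twisting parameter and with symmetry breaking. We prove this classification for every compact simple group and arbitrary knot charges, on the plane and on every compact Riemann surface. Solutions correspond bijectively to opers with apparent singularities, and no stability condition is needed. On the plane, for generic parameters, the number of solutions of magnetic charge $\mu$ is the multiplicity of the weight $\mu$ in the tensor product of the dual-group representations labelling the knots.

## 1. Introduction

### 1.1. The problem and previous results

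Witten [W] conjectured that the Jones polynomial counts solutions of the Kapustin–Witten equations with a Nahm pole and a knot singularity. Gaiotto and Witten [GW] approached this by stretching the knot into a braid. The first step is to find the solutions for straight parallel strands. These solve the extended Bogomolny equations, which depend on an angle $\beta$. The value $\beta=0$ is degenerate for this purpose, and their derivation uses $\beta\ne0$ on $\mathbb C\times\mathbb R^+$, with a nonzero Higgs field at infinity. They predicted that the solutions then correspond to opers with trivial monodromy, and hence to solutions of Bethe equations.

For $\beta=0$, Witten [W] and Mikhaylov [Mi] found the one-knot model solutions. He and Mazzeo proved a Kobayashi–Hitchin correspondence with knots for $SU(n)$ and stable Higgs bundles on compact surfaces [HM1, HM2]. On the plane there are results for $SU(2)$ with nilpotent Higgs field [HM1, D1] and with real symmetry breaking [Su].

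For $\beta\neq0$, the best results I know are these.

* He and Mazzeo [HM3] proved the correspondence with opers **without knots**, for $SU(n)$ in genus at least two. They left the case of knots open.
* Dimakis [D2] constructed the model solution for **one knot**, for $SU(2)$ without symmetry breaking.

The holomorphic side of the expected correspondence is studied in [FFR, R, DDX]. Here we prove the correspondence itself.

### 1.2. Equations and boundary conditions

Let $G$ be a compact connected simple group with trivial centre, and let $\mathfrak g=\operatorname{Lie}G_{\mathbb C}$. We regard both as matrices through the adjoint representation, with $G$ unitary. Fix a Borel subgroup $B=TN\subset G_{\mathbb C}$ with $T^*=T$ and simple roots $\alpha_i$. Define $\rho\in\mathfrak t$ by $\alpha_i(\rho)=1$. Choose root vectors $f_i$ for $-\alpha_i$ so that $f=\sum f_i$ satisfies $[f^*,f]=2\rho$.

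Let $\Sigma$ be the Euclidean plane $\mathbb C$, or a compact Riemann surface with any conformal metric $\gamma^2|dz|^2$. Put $X=\Sigma\times(0,\infty)_y$. Fix $\beta\in(0,\pi/2)$ and set
$$a=4\cos^2\beta,\qquad b=4\sin^2\beta,\qquad \kappa=2\sin\beta .$$
The fields are a $G$-connection $\nabla$ on $X$ and anti-Hermitian adjoint-valued fields $\phi=\phi_zdz+\phi_{\bar z}d\bar z$ and $\psi$. They are equivalent to the complex connection
$$\mathcal D_{\bar z}=\nabla_{\bar z}-\tan\beta\,\phi_{\bar z},\qquad \mathcal D_z=\nabla_z+\cot\beta\,\phi_z,\qquad \mathcal D_y=\nabla_y-i\psi .$$
The *twisted extended Bogomolny equations* are
$$\mathcal D\text{ is flat},\qquad \gamma^{-2}\big(a[\mathcal D_{\bar z},\mathcal D_{\bar z}^\dagger]+b[\mathcal D_z,\mathcal D_z^\dagger]\big)+[\mathcal D_y,\mathcal D_y^\dagger]=0. \tag{1}$$
Here $(\partial_v+\Theta_v)^\dagger=-\partial_{\bar v}+\Theta_v^*$, where $\mathcal D=d+\Theta$ in a unitary frame. These are the Kapustin–Witten equations with $t=\tan(\frac\pi4-\frac{3\beta}2)$ for $x^1$-invariant fields with $\phi_y=0$ and $(A_1,\phi_1)=(\psi\sin\beta,\psi\cos\beta)$; see [GW, HM3]. We write $\Phi=\phi_z/(\sin\beta\cos\beta)$.

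The *tilted Nahm pole* is
$$\Theta_N=\frac{f\,dz}{Y}-\rho\,\frac{dy}{y},\qquad Y=\frac{\kappa y}{\gamma}.$$
It solves (1) when $\gamma$ is constant. Let $D=\{z_1,\dots,z_n\}\subset\Sigma$ be the positions of the knots. Put $r(z)=\min(r_0,\operatorname{dist}(z,D))$, with $r_0$ small and fixed. We impose three conditions, with constants $C$ and $\epsilon\in(0,1)$ that may depend on the solution.

* **(N)** For each $z_0\notin D$, with $r=r(z_0)$, there is a unitary frame on $\{\operatorname{dist}(z,z_0)<r/2,\ y<r\}$ in which $|\Theta-\Theta_N|\le Cy^{-1}(y/r)^\epsilon$.
* **(K)** $|\phi|+|\psi|\le C/y$ for $y\le1$.
* **(∞)** $\psi$ is bounded for $y\geq 1$, and $\sup_\Sigma|\psi|\to0$ as $y\to\infty$.

We use the standard coordinate on $\mathbb C$, and a fixed finite atlas on a compact surface. A change of chart alters $\Theta_N$ by a unitary gauge transformation and a bounded term, so it preserves (N).

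No model is prescribed at the knots, and nothing is assumed about $\phi$ as $y\to\infty$. The usual asymptotics will be deduced.

### 1.3. Opers

An *oper with knots in $D$* is a flat $G_{\mathbb C}$-bundle on all of $\Sigma$ with a holomorphic reduction to $B$, subject to the following condition. In a coordinate centred at any point, and in a suitable holomorphic frame of the reduction, the connection is
$$d+\big(\theta_\lambda+\theta_+(z)\big)dz,\qquad \theta_\lambda=\sum_i z^{\alpha_i(\lambda)}f_i,\qquad \theta_+(z)\in\mathfrak b. \tag{2}$$
Here $\lambda$ is a dominant coweight, and $\lambda=0$ off $D$. Its value $\lambda_k$ at $z_k$ is the *charge* of that knot.

Off $D$, each coordinate determines a unique *canonical frame* [BD]. In it the connection is $d+\theta\,dz$, with $\theta=f+v(z)$ and $v\in\ker\operatorname{ad}f^*$. From any frame with $\theta\in f+\mathfrak b$, it is reached by an $N$-valued gauge transformation that is polynomial in $\theta$ and its derivatives. We write $v_j$ for the component of $v$ of $\rho$-weight $j$.

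When $\Sigma=\mathbb C$ we also require that **$v$ is bounded near $\infty$**. The semisimple part of $\theta(\infty)$ is then conjugate to some $c\in\mathfrak t$, which we call the *leading term*.

### 1.4. Results

**Theorem A.** *Assign to a solution of (1) its flat connection $\mathcal D$, together with the Borel subalgebras formed by the $\mathcal D_y$-parallel adjoint sections that stay bounded as $y\to0$. This is a bijection*
$$\{\text{solutions satisfying (N), (K), }(\infty)\}/\text{gauge}\ \longrightarrow\ \{\text{opers with knots in }D\}/\text{isomorphism}.$$

**Theorem B.** *The solutions have the following asymptotics.*

1. *For each dominant coweight $\lambda$, the solution on the plane attached to $d+\theta_\lambda dz$ is invariant under rotations and dilations. Near any knot of charge $\lambda$, in a suitable unitary frame, $\Theta$ differs by $O(y^{-1/2})$ from the pull-back of this model by $(z,y)\mapsto(z,y/\gamma)$.*
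2. *On the plane, $\psi=O(1/y)$ and $\Phi$ approaches the $G$-orbit of the leading term $c$ as $y\to\infty$, uniformly in $z$. If $c$ is regular, there are a coweight $\mu$ and a flat frame whose root vectors satisfy*
$$|e_\alpha|\asymp|e^{-\alpha(c)z}|\,(|z|^2+y^2)^{\alpha(\mu)/2}\qquad(y\ge1). \tag{3}$$
3. *On a compact surface, if the monodromy is completely reducible, the solution converges smoothly to a solution of Hitchin's equations as $y\to\infty$.*

The growth (3) is that of a Dirac monopole of charge $\mu$ in the vacuum $c$. We call $\mu$ the *magnetic charge*.

Let $V=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$, where $V_\lambda$ is the irreducible representation of the Langlands dual Lie algebra with highest weight $\lambda$. Let $V[\mu]$ denote a weight space.

**Theorem C.** *Let $\Sigma=\mathbb C$. Fix knots $(z_k,\lambda_k)$ and a regular vacuum $c\in\mathfrak t$. The solutions of magnetic charge $\mu$ are in bijection with the joint eigenvalues of the Gaudin algebra on $V[\mu]$. In particular:*

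* *such a solution exists if and only if $V[\mu]\ne0$;*
* *there are at most $\dim V[\mu]$ of them;*
* *there are exactly $\dim V[\mu]$ for generic $(z_k,c)$, and whenever all $z_k$ and all $\alpha_i(c)$ are real.*

*For $c=0$ and generic or real $z_k$, the number of solutions is the number of irreducible summands of $V$.*

One can also break the symmetry with $\psi$. For $m=m^*\in\mathfrak t$, consider the condition

* **(∞$_{c,m}$)** $\phi$ and $\psi$ are bounded for $y\ge1$. As $y\to\infty$, uniformly in $z$, the pair $(\Phi,i\psi)$ approaches the $G$-orbit of $(c,m)$, and $\nabla\phi,\nabla\psi\to0$.

**Theorem D.** *For regular $c$ and any $m$, the solutions on the plane satisfying (N), (K) and (∞$_{c,m}$) correspond bijectively to opers with leading term $c$. The counts in Theorem C therefore hold in all these vacua.*

These theorems establish the stationary part of the Gaiotto–Witten programme. The time-dependent part, and with it Witten's conjecture, is not addressed here.

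The analysis uses the maximum principle for the distance between Hermitian metrics, as in Donaldson [Do] and Simpson [Si1]. We combine it with exhaustion and barriers, as in Ni–Ren [NR]. The main observation is that the errors of a crude approximate solution, both at the knots and at spatial infinity, are dominated by $-\Delta\sqrt{y/R}$, where $R$ is a radial distance. This barrier is bounded, so no model solution is needed in advance.

## 2. The equation for a metric

Let $E$ be a flat complex vector bundle over a domain in $X$, with a Hermitian metric $H$. In a flat frame define $J=J_H=H^{-1}dH$ and
$$\tau_H=\gamma^{-2}\big(a\,\partial_{\bar z}J_z+b\,\partial_zJ_{\bar z}\big)+\partial_yJ_y .$$
In a unitary frame, $J=-(\Theta+\Theta^*)$ and the derivatives become $\mathcal D$-derivatives. For the adjoint bundle this gives
$$J_z=-\Phi,\qquad J_y=2i\psi,$$
and the second equation in (1) becomes $\tau_H=0$. We call any such $H$ a *solution*. A metric on the adjoint bundle is *compatible* if it comes from a reduction to $G$. Solutions of (1) are thus flat $G_{\mathbb C}$-bundles with a compatible solution $H$.

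Let $\Delta=4\gamma^{-2}\partial_z\partial_{\bar z}+\partial_y^2$. Since $a+b=4$, in a flat frame we have
$$\Delta H=H\tau_H+\gamma^{-2}\big(aH_{\bar z}H^{-1}H_z+bH_zH^{-1}H_{\bar z}\big)+H_yH^{-1}H_y. \tag{4}$$
The last three terms are nonnegative Hermitian matrices. Duals and tensor products of solutions are solutions. Hence, for a solution, *the squared norm of a flat section of $E$, $E^*$ or $\operatorname{End}E$ is subharmonic*.

If $H=Ke^s$ with $s$ self-adjoint for $K$, then $d(H,K)=|s|$ is the Riemannian distance in the space of metrics.

**Lemma 1.** *We have $\frac12\Delta|s|^2=\operatorname{tr}((\tau_H-\tau_K)s)+e(s)$, where $e(s)\geq0$ and*

1. *$e(s)\ge|\nabla|s||^2$ where $s\neq0$;*
2. *$e(s)\ge(|J_{H,y}|_H-|J_{K,y}|_K)^2$;*
3. *$e(s)\ge C_M^{-1}|J_H-J_K|^2$ where $|s|\le M$.*

*Proof.* For $v\in\{z,\bar z,y\}$ put $s_v=\partial_vs+[J_{K,v},s]$. Its $K$-adjoint is $\partial_{\bar v}s$. The operator $\Upsilon=(1-e^{-\operatorname{ad}s})/\operatorname{ad}s$ is positive, self-adjoint and fixes $s$. Moreover
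$$W_v:=J_{H,v}-J_{K,v}=\Upsilon s_v.$$
Thus $\operatorname{tr}(W_vs)=\frac12\partial_v|s|^2$, and
$$\tfrac12\partial_{\bar v}\partial_v|s|^2=\operatorname{tr}\big((\partial_{\bar v}W_v)s\big)+\langle\Upsilon s_v,s_v\rangle_K .$$
Summing with weights $a\gamma^{-2}$, $b\gamma^{-2}$, $1$ gives the identity and defines $e(s)$. Projecting $s_v$ onto $s$ gives (1), and (3) is immediate.

For (2), write the Hermitian matrices $P=J_{K,y}$ and $Q=e^{s/2}J_{H,y}e^{-s/2}$ in an orthonormal eigenbasis of $s$. Let $t=t_{ij}$ be half the difference of the $i$th and $j$th eigenvalues. Pairing $(i,j)$ with $(j,i)$ gives
$$\langle\Upsilon s_y,s_y\rangle=\sum_{i,j}\Big(t\coth t\,(|P_{ij}|^2+|Q_{ij}|^2)-\frac{2t}{\sinh t}\operatorname{Re}P_{ij}\overline{Q_{ij}}\Big)\ge(|P|-|Q|)^2.\qquad\square$$

It follows that
$$\Delta\,d(H,K)\ge-|\tau_H|_H-|\tau_K|_K\quad\text{where }H\neq K. \tag{5}$$
So the distance between two solutions is subharmonic. Passing to a limit, *$|H^{-1}\dot H|_H$ is subharmonic for any smooth family of solutions*. Translation in $y$ shows in particular that $|J_y|$ is subharmonic.

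**Lemma 2 (interior estimate).** *In a flat frame on the unit ball, suppose that $K^{\pm1}$ and $\gamma^{\pm1}$ have fixed bounds on all derivatives. If $d(H,K)+|\tau_H|\le M$, then*
$$\|H-K\|_{C^1(B_{1/2})}\le C_M\sup\big(d(H,K)+|\tau_H|+|\tau_K|\big).$$
*If $\tau_H=0$, all derivatives of $H$ are uniformly bounded on $B_{1/2}$.*

*Proof.* We first bound $\nabla H$ on $B_{3/4}$. If there were no bound, take a sequence of counterexamples and rescale at the maxima of $(\frac78-|x|)|\nabla H(x)|$ on $B_{7/8}$. By (4) and elliptic estimates, a subsequence converges in $C^1_{loc}$ to a nonconstant solution $H$ on flat $\mathbb R^3$, with $H^{\pm1}$ bounded.

The means of a bounded subharmonic function on $\mathbb R^3$ over large balls converge to its supremum. Apply this to $H(x,x)$ for each constant vector $x$. The means of $H$ then converge to a matrix $H_\infty\ge H$, so the means of $|H_\infty-H|$ tend to zero. Hence the means of $H^{-1}$ converge to $H_\infty^{-1}$. The same argument for the dual metric gives $H^{-1}\le H_\infty^{-1}$. Thus $H=H_\infty$, a contradiction.

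Now subtract (4) for $K$ from (4) for $H$. With the gradient bounded,
$$|\Delta(H-K)|\le C\big(|H-K|+|\nabla(H-K)|+|\tau_H|+|\tau_K|\big).$$
Interior $W^{2,p}$ estimates and bootstrapping finish the proof. $\square$

**Lemma 3 (barriers).** *Let $K$ be a smooth metric over $X$, and let $\omega\ge0$ be a smooth function with $\Delta\omega\le-|\tau_K|$. Then there is a solution $H$ over $X$ with $d(H,K)\le\omega$.*

*Proof.* On a smooth relatively compact domain $U\subset X$, consider for $0\le t\le1$ the problem
$$e^{s/2}\tau_{Ke^s}e^{-s/2}=(1-t)\tau_K,\qquad s|_{\partial U}=0 .$$
The principal part is $e^{\operatorname{ad}s/2}\Upsilon\,\Delta s$, and its coefficient is invertible on self-adjoint endomorphisms. After inverting this coefficient and a Dirichlet Laplacian, we obtain a fixed point problem for a compact map on $C^1(\bar U)$.

By (5), every solution satisfies $|s|\le C_U\operatorname{dist}(\cdot,\partial U)$. Apply Lemma 2, after rescaling, on balls whose radius is comparable to their distance from $\partial U$. This gives $\|s\|_{C^1}\le C_U$.

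At $t=0$, Lemma 1 shows that $|s|^2$ is subharmonic, so $s=0$. The quadratic part of the same identity shows that $|\xi|^2$ is subharmonic for $\xi$ in the kernel of the linearization, so this kernel is zero. The Leray–Schauder degree is therefore $\pm1$, and there is a solution $H_U$ at $t=1$.

By (5), $d(H_U,K)\le\omega$. Exhaust $X$ and use Lemma 2 to pass to a limit. $\square$

**Lemma 4 (uniqueness).** *Let $H,H'$ be solutions on the same flat bundle. Suppose that $d=d(H,H')$ is bounded on each slab $\{y\le y_1\}$, tends to zero at the boundary points outside $D$, and satisfies $\sup_\Sigma d=o(y)$ as $y\to\infty$. Then $H=H'$.*

*Proof.* Fix $\eta>0$. For large $y_1$, the function $d-\eta y$ is bounded and subharmonic on the slab. Its boundary values are nonpositive except at finitely many points. The extended maximum principle for bounded functions on a slab gives $d\le\eta y$. Let $\eta\to0$. $\square$

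## 3. From solutions to opers

Given an oper and a coordinate, let $K_N$ be the metric represented by $Y^{2\rho}$ in the canonical frame.

**Proposition 5.** *A solution satisfying (N) determines an oper with knots in $D$, by the rule in Theorem A. Moreover $d(H,K_N)\le C(y/r)^\epsilon$ for $y<r(z)$.*

*Proof.* Rescale a box in (N) to unit size and centre it at $z=0$. All constants below are independent of the box. Let $g$ be the $G_{\mathbb C}$-valued solution of $dg=-\Theta g$ with $g(0,\frac12)=1$. In the corresponding flat frame, $H=g^*g$.

*Vertical behaviour.* We have $\partial_yg=(\rho/y+\mathcal E)g$ with $|\mathcal E|\le Cy^{\epsilon-1}$. As in Levinson's theorem, we seek a solution $e^\xi Y^\rho$ with $\xi\in\mathfrak g$. The equation becomes
$$\partial_y\xi=\frac{[\rho,\xi]}y+\frac{\operatorname{ad}\xi}{e^{\operatorname{ad}\xi}-1}\,\mathcal E .$$
Use the integrating factor $y^{-j}$ on the component of $\rho$-weight $j$. Integrate from $0$ if $j\le0$, and from a small fixed $y_0$ if $j\ge1$. This gives a contraction on a ball in the norm $\sup_{y\le y_0}y^{-\epsilon}|\xi|$. Hence
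$$g(z,y)=(1+O(y^\epsilon))\,Y^\rho u(z), \tag{6}$$
with $u(z)$ in a fixed compact subset of $G_{\mathbb C}$.

*Horizontal behaviour.* Transport from $z$ to $z+\delta$ at height $y=|\delta|$. By (N) and (6),
$$Y^\rho u(z+\delta)u(z)^{-1}Y^{-\rho}=\exp(-\delta f/Y)+O(|\delta|^\epsilon).$$
The exponential stays in a compact subset of the opposite unipotent group $N_-$. Take the Gauss decomposition in $NTN_-$ and conjugate back. This gives
$$u(z+\delta)u(z)^{-1}\in N\,t_\delta\exp\big(-\delta f+O(|\delta|^{1+\epsilon})\big),\qquad t_\delta=1+O(|\delta|^\epsilon)\in T. \tag{7}$$

On a disc of fixed radius we can therefore write $u=n\,t\,n_-\,u(0)$, with bounded factors in $N$, $T$, $N_-$. By (7), $n_-$ is complex differentiable everywhere, with $n_-'n_-^{-1}=-\operatorname{Ad}(t^{-1})f$. So $n_-$ is holomorphic. Since $G$ has trivial centre, the simple roots are coordinates on $T$, and $t$ is holomorphic too.

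The map $u_1=tn_-u(0)$ satisfies $-u_1'u_1^{-1}=f-t't^{-1}$, so it defines an oper. By (6), its Borel subalgebras consist of the parallel sections that are bounded as $y\to0$. The local constructions therefore agree.

On a smaller disc, Cauchy estimates bound the canonical coefficient $v$ and the transformation to the canonical frame. Multiplying $u$ on the left by a bounded $N$-valued function changes $Y^\rho u$ by a factor $1+O(y)$. So (6) gives the estimate for $d(H,K_N)$.

*Knots and infinity.* Undoing the scaling gives $|v_j|\le Cr^{-j-1}$. On the plane this says that $v$ is bounded at infinity. At a knot it says that gauging by $z^\rho$ leaves at most a simple pole. Flat sections are single-valued near the knot, because $\mathcal D$ is smooth for $y>0$. They are therefore meromorphic in the canonical frame. The map to the projective variety $B\backslash G_{\mathbb C}$ that defines the reduction thus extends holomorphically across the knot. This gives the form (2). $\square$

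**Injectivity in Theorem A.** Let $H,H'$ have the same oper. By Proposition 5, $d(H,H')\le C(y/r)^\epsilon$ for $y<r$. Any point with $r\le y\le1$ can be joined to this region by a path on which $\int ds/y$ is uniformly bounded. So (K) bounds $d(H,H')$ for $y\le1$. Finally, $|\partial_yd|\le2|\psi|+2|\psi'|$. By (∞), Lemma 4 applies. $\square$

## 4. Opers on the plane near infinity

For $c\in\mathfrak t$, let $L\subset G_{\mathbb C}$ be its centralizer, a connected Levi subgroup. Choose a principal nilpotent $f_L\in\mathfrak l$ and $\rho_L\in\mathfrak t$ with $[f_L^*,f_L]=2\rho_L$ and $[\rho_L,f_L]=-f_L$. Both are zero if $c$ is regular.

We use two known results.

* *Halphen's theorem for systems* [GUW]. Suppose that $\theta$ is a rational matrix, bounded at infinity, and that all solutions of $u'=-\theta u$ are meromorphic on $\mathbb C$. Then there is a basis of solutions, each of the form $e^{-\chi z}$ times a rational vector.
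* *Kostant's slice theorem* [Ko]. Put $\mathfrak v=\mathfrak l\cap\ker\operatorname{ad}f_L^*$. Then $\mathfrak l=\mathfrak v\oplus[f_L,\mathfrak l]$. Every element of $f_L+\mathfrak v$ is regular in $\mathfrak l$, and only $f_L$ is nilpotent.

**Proposition 6.** *Let $u(z)$ be the matrix of a flat frame in the canonical frame of an oper on $\mathbb C$. The flat frame can be chosen so that, near $\infty$,*
$$u(z)=k(z)\,w(z)\,e^{-zc}.$$
*Here $c$ is the leading term, $k$ is $G_{\mathbb C}$-valued and holomorphic at $\infty$, and $w$ is $L$-valued and meromorphic at $\infty$. The function $\theta_L=-w'w^{-1}$ equals $f_L+O(1/z)$, and its component of $\rho_L$-weight $j\ge0$ is $O(z^{-j-1})$.*

*Proof.* By Halphen's theorem, $\mathfrak g=\bigoplus\mathfrak g_\chi$, where $\mathfrak g_\chi$ consists of those $x$ for which $e^{\chi z}u(z)x$ is rational. Since $u(z)$ preserves brackets, this is a grading. The operator acting by $\chi$ on $\mathfrak g_\chi$ is thus a semisimple derivation, that is, an element $c\in\mathfrak g$. Choose the flat frame so that $c\in\mathfrak t$. Then $ue^{zc}$ is rational. Let $q$ be a polynomial clearing its denominators.

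The functions $\zeta=q\,ux$, for $x\in\mathfrak g$, are exponential polynomials of bounded degree. By Hermite interpolation, there is one polynomial $P$ with $P(\partial_z)\zeta=q\,ucx$ for all $x$. Also $\zeta'=(q'/q-\theta)\zeta$, so $|\zeta^{(l)}|\le C_l|\zeta|$ near infinity. Hence $ucu^{-1}$ is bounded there.

Thus $ucu^{-1}$ extends holomorphically to $\infty$, with values in the closed orbit $G_{\mathbb C}/L$. Lift it, writing $ucu^{-1}=kck^{-1}$. Then $w=k^{-1}ue^{zc}$ takes values in $L$, and
$$c+\theta_L=k^{-1}\theta k+k^{-1}k'$$
is holomorphic at $\infty$.

We need the following form of the Fuchs criterion.

$(*)$ *Suppose that $w_1^{\pm1}$ are holomorphic and of polynomial growth in a sector, and that $z^pw_1'w_1^{-1}\to A$ with $0\le p<1$. Then $A$ is nilpotent.*

Indeed, induction and Cauchy estimates give $z^{pl}w_1^{(l)}w_1^{-1}\to A^l$ along an interior ray. The left side is $O(|z|^{C-(1-p)l})$ with $C$ independent of $l$. So $A^l=0$ for large $l$.

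Taking $p=0$ shows that $\theta_L(\infty)$ is nilpotent, so $c$ is the leading term. Since $\theta(\infty)$ is regular, $\theta_L(\infty)$ is principal in $\mathfrak l$. We may assume it equals $f_L$. Successive gauge transformations $\exp(\xi z^{-l})$, with $\xi\in\mathfrak l$, can be absorbed into $k$. They arrange that
$$\theta_L=f_L+\tilde v(z)+O(z^{-M}),\qquad \tilde v\in\mathfrak v,\quad \tilde v(\infty)=0,$$
with $M$ as large as we wish.

Let $p=\min_j\operatorname{ord}_\infty(\tilde v_j)/(j+1)>0$, and suppose $p<1$. Then $w_1=z^{p\rho_L}w$ satisfies $-z^pw_1'w_1^{-1}\to f_L+v^0$ with $0\ne v^0\in\mathfrak v$. This contradicts $(*)$. So $p\ge1$. $\square$

If $c=0$, we may take $k=1$, and the oper has a regular singularity at infinity. If $c$ is regular, then $L=T$, and $w$ is $z^\mu$ times a $T$-valued function holomorphic at $\infty$. This defines the coweight $\mu$.

## 5. Existence

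Fix an oper, and let $E$ be its flat adjoint bundle, pulled back to $X$. Write $\bar c=c^*$.

### 5.1. An approximate solution

**Proposition 7.** *There is a smooth metric $K$ on $E$ with the following properties. On balls of radius comparable to $\min(y,1)$ it satisfies, after rescaling, the hypotheses of Lemma 2 uniformly.*

1. *For $y\le1$ it is compatible. It induces the given oper, and in the boxes of (N) it has $\Theta=\Theta_N+O(1/r)$. For $y\le2$ we have $|\tau_K|\le C/(y(y+r))$.*
2. *On the plane it is compatible everywhere, and $|\tau_K|\le C/(y(y+|z|))$ for $y\ge2$. For large $y$ it is $L$-valued in the flat frame, with $J_K=-c\,dz-\bar c\,d\bar z+O(1/y)$.*
3. *On a compact surface, $|\tau_K|\le Cy^{-2}$ and $|J_{K,y}|\le C/y$ for $y\ge2$. If the monodromy is completely reducible, $K$ is a $y$-independent solution there.*

*Proof.* In this proof, an estimate *at scale $\ell$* includes all derivatives, each costing a factor $1/\ell$. We use two consequences of the formula for $\tau$, valid for bounded $\eta$.

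* If $\Theta=O(1/\ell)$ in a unitary frame is changed by $O(\eta/\ell)$, then $\tau$ changes by $O(\eta/\ell^2)$.
* If $K'=Ke^s$ with $s=O(\eta)$, then the interpolation $Ke^{\chi s}$, with a cutoff $\chi$, makes a change of this size. It preserves compatibility, and it preserves the property of being $L$-valued.

*Near the boundary, away from the knots.* Use $K_N$. At scale $y$ it has $\Theta=\Theta_N+O(1)$, so $\tau=O(1/y)$. On the plane this is uniform at infinity, because $v$ is bounded. The canonical frames of two coordinates differ by $(d\tilde z/dz)^{-\rho}$ and an $N$-valued factor. The corresponding metrics therefore differ by $O(y)$, and interpolation preserves the estimates.

*Near a knot.* In the frame (2), use
$$K=R^{2\lambda}Y^{2\rho},\qquad R^2=|z|^2+y^2 .$$
In the associated unitary frame,
$$\Theta=\sum_i\Big(\frac zR\Big)^{\alpha_i(\lambda)}\frac{f_i\,dz}{Y}+\operatorname{Ad}(R^\lambda Y^\rho)\theta_+\,dz-\lambda\frac{dR}R-\rho\frac{dY}Y .$$
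The second term is $O(1)$, because $\lambda$ is dominant and $\theta_+\in\mathfrak b$. For $y\ge|z|$ we have $\Theta=O(1/y)$ at scale $y$. For $y\lesssim|z|$, the unitary transformation $(z/|z|)^\lambda$ gives $\Theta=\Theta_N+O(1/|z|)$. In both regions $\tau=O(1/(yR))$. On a fixed annulus this metric differs from $K_N$ by $O(y)$, so we can interpolate. This proves (1).

*Infinity in the plane.* Work in the flat frame of Proposition 6. For $L$-valued $\tilde K$, the metric $K=e^{-zc-\bar z\bar c}\tilde K$ satisfies
$$J_K=J_{\tilde K}-c\,dz-\bar c\,d\bar z,\qquad \tau_K=\tau_{\tilde K}.$$
For large $|z|$ and $1\le y\le2|z|$, take
$$\tilde K_1=w(z)^*(\kappa y)^{2\rho_L}w(z).$$
Its connection form is the Nahm pole of $L$ plus $\operatorname{Ad}((\kappa y)^{\rho_L})(\theta_L-f_L)\,dz$. By Proposition 6, the extra term is $O(1/|z|)$ at scale $y$. So $\tau=O(1/(y|z|))$.

For large $y\ge|z|$, take
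$$\tilde K_2=w(y)^*(\kappa y)^{2\rho_L}w(y).$$
The function $w_1=z^{\rho_L}w$ satisfies $w_1'w_1^{-1}=O(1/z)$. Hence $\tilde K_2$ has $J=O(1/y)$ and $\tau=O(y^{-2})$. For the same reason, $\tilde K_1$ and $\tilde K_2$ differ by $O(1)$ at scale $y$ where $|z|\le y\le2|z|$. Interpolate between them there.

For $1\le y\le2$ and large $|z|$, the resulting metric differs from $K_N$ by $O(1)$ at scale $1$, because $k$ is holomorphic at infinity. Interpolate again, and extend compatibly over the remaining compact set. This proves (2).

*Infinity on a compact surface.* Choose an increasing flat filtration of $E$ with irreducible quotients $E_1,E_2,\dots$. An irreducible flat bundle has a metric for which $(\nabla,\phi)$ solves Hitchin's equations. This is the nonabelian Hodge theorem for $\lambda$-connections, with parameter $\tan\beta$ [Si2, Mo]. Such a metric is a $y$-independent solution; call it $K_j$ on $E_j$.

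Split the filtration smoothly and put $K=\bigoplus y^{4j}K_j$ for $y\ge2$. The off-diagonal part of the connection is $O(y^{-2})$ at scale $1$, and the scalar factors contribute $O(y^{-2})$ to $\tau$. In the completely reducible case, use a flat splitting and $K=\bigoplus K_j$ instead. Interpolate over $1\le y\le2$. $\square$

### 5.2. The barrier

In Euclidean space, let $R$ be the distance to a point with $y\le0$. The functions $y$ and $1/R$ are harmonic, and $\partial_yR\ge0$. Hence
$$-\Delta\sqrt{y/R}=\tfrac14\sqrt{y/R}\;|\nabla\log y+\nabla\log R|^2\ \ge\ \frac{\sqrt{y/R}}{4y^2}\ \ge\ \frac1{4yR}. \tag{8}$$

At the knot $z_k$, choose a centred coordinate with $\gamma(0)=1$. Let $R_k^2=|z|^2+y^2$, and let $\chi_k$ be a product of cutoffs in $z$ and $y$, equal to $1$ near the knot. The curved metric changes the left side of (8) by $O(R_k^{-1}\sqrt{y/R_k})$, which is absorbed when the support of $\chi_k$ is small. The cutoff contributes only bounded terms.

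Set
$$\omega=C_1\Big(\sum_k\chi_k\sqrt{y/R_k}+\omega_\infty\Big)+C_2\sqrt{\frac y{1+y}} .$$
On the plane, take $\omega_\infty=\sqrt{y/R}$, with $R$ the distance to $(z,y)=(0,-1)$. On a compact surface, take $\omega_\infty=\log(1+y)$, or $\omega_\infty=0$ in the completely reducible case.

The function $\sqrt{y/(1+y)}$ is concave. On any bounded range of $y$, its Laplacian is at most $-C^{-1}y^{-3/2}$. So (8) and Proposition 7 give $\Delta\omega\le-|\tau_K|$ when $C_2\gg C_1\gg1$. Lemma 3 yields a solution $H=Ke^s$ with
$$|s|\le C\min\big(1,\sqrt{y/r}\big)\quad(y\le1),\qquad |s|\le C\log(1+y)\quad(y\ge1). \tag{9}$$
On the plane, and in the completely reducible case, $s$ is bounded.

### 5.3. The boundary conditions

**Decay of $\psi$.** For large $y_1$, let $Q$ be a ball of radius $y_1/2$ centred at height $y_1$. If $\Sigma$ is compact, take $Q=\Sigma\times[y_1/2,3y_1/2]$ instead. Integrate the identity of Lemma 1 against a cutoff on a slightly larger region $Q'$, with Laplacian $O(y_1^{-2})$. Since $\tau_K=O(y^{-2})$, we obtain
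$$\frac1{|Q|}\int_Qe(s)\le Cy_1^{-2}\big(1+\sup_{Q'}|s|\big)^2. \tag{10}$$

A nonnegative subharmonic function is bounded at the centre of $Q$ by $C$ times its mean. On the cylinder, this follows from the local mean value inequality and the convexity of its slice averages. Apply this to $|J_{H,y}|^2$, and use Lemma 1(2) and $|J_{K,y}|\le C/y$. We get $|J_{H,y}|=O(y^{-1}\log y)$, and $O(1/y)$ when $s$ is bounded. Lemma 2 covers bounded ranges of $y\geq 1$. This proves (∞).

**Compatibility.** The trace form gives a flat splitting $\operatorname{End}E=\operatorname{ad}E\oplus(\operatorname{ad}E)^\perp$. Let $\iota$ act by $+1$ and $-1$ on the two summands. It is an isometry for the metric induced by any compatible metric.

Let $\hat H$ be the metric induced by $H$ on $\operatorname{End}E$. The solutions $\hat H$ and $\iota^*\hat H$ are at distance at most $C|s|$ for $y\le1$. The $y$-derivative of their distance is at most $C|J_{H,y}|$. By Lemma 4 they agree, so $\operatorname{ad}E$ is closed under $H$-adjoints.

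At a point, write $H=K'e^{s'}$ with $K'$ compatible. Conjugation by $e^{s'}$ then preserves $\operatorname{ad}E$, and hence so does $[s',\cdot]$. Derivations of $\mathfrak g$ are inner, so Schur's lemma shows that $s'$ is an element of $\operatorname{ad}E$ plus a scalar. Apply Lemma 4 to $\det H$ and the flat metric that compatible metrics induce on $\det E$. The scalar vanishes, so $H$ is compatible.

**Conditions (N) and (K).** Apply Lemma 2 at scale $y$ and use (9). This gives $|J_H|\le C/y$ for $y\le1$, and
$$|s|+y|\nabla s|\le C\sqrt{y/r}\qquad(y<r).$$
Multiplying a $K$-unitary frame by $e^{-s/2}$ gives (N) with $\epsilon=\frac12$. The metrics $H$ and $K$ have the same bounded sections as $y\to0$, so $H$ induces the given oper. This completes the proof of Theorem A. $\square$

## 6. Proof of Theorem B

**(1)** The oper $d+\theta_\lambda dz$ is invariant under $z\mapsto tz$, combined with the gauge transformation $t^{\lambda+\rho}$. Its coefficients $v_j$ are constant multiples of $z^{-j-1}$, so Theorem A applies. Let $H_\lambda$ be its solution, written in this frame. The boundary conditions are invariant under rotations and dilations. Uniqueness therefore gives
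$$H_\lambda(tz,|t|y)=(t^{\lambda+\rho})^*H_\lambda(z,y)\,t^{\lambda+\rho}\qquad(t\in\mathbb C^*).$$
By (9) and homogeneity, $H_\lambda$ is within $C\sqrt{y/R}$ of $R^{2\lambda}(\kappa y)^{2\rho}$. Lemma 2 bounds its derivatives at scale $y$.

Near a knot of a general oper, put $K'(z,y)=H_\lambda(z,y/\gamma(z))$ in the frame (2). The term $\theta_+$ is $O(1)$ for this metric. On a ball of radius $y/2$, the function $\gamma$ is constant up to $O(y)$. Hence $\tau_{K'}=O(1/y)$.

On a small half-ball about the knot, $d(H,K')$ is bounded. It vanishes on the flat boundary away from the knot, and it is $O(\sqrt y)$ on the hemisphere. Since $\Delta\sqrt y=-\frac14y^{-3/2}$, (5) and the extended maximum principle give $d(H,K')\le C\sqrt y$. Lemma 2 now gives the estimate for $\Theta$.

**(2)** The decay of $\psi$ was proved in §5.3. Regard $c$ and $\bar c$ as flat sections. They have bounded $H$-norm, because $s$ is bounded. By (10) and Lemma 1(3), the means over $Q$ of $|J_z+c|^2$ and $|J_{\bar z}+\bar c|^2$ are $O(y_1^{-2})$. Since $J_{\bar z}=J_z^{*H}$, the same holds for $|c^{*H}-\bar c|^2$.

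For $v\in\mathbb C$, the metrics $e^{t\bar v\bar c}H(z+tv,y)e^{tvc}$ form a family of solutions. Hence the norm of $v(J_z+c)+(v(J_z+c))^{*H}$ is subharmonic. The function
$$|c^{*H}-\bar c|_H^2=|c|_H^2+|\bar c|_H^2-2\operatorname{tr}(c\bar c)$$
is also subharmonic. The mean value inequality, with $v=1$ and $v=i$, gives
$$\Phi=c+O(1/y),\qquad c^{*H}=\bar c+O(1/y). \tag{11}$$
In unitary frames, the flat section $c$ is thus a bounded element of a closed $G_{\mathbb C}$-orbit, and its commutator with its adjoint tends to zero. The normal elements of this orbit form the $G$-orbit of $c$. This proves the convergence of $\Phi$. For regular $c$, (3) holds for $K$ by construction, and hence for $H$.

**(3)** Here $H$ stays at bounded distance from a $y$-independent metric for $y\geq2$, and $J_y\to0$. By Lemma 2, a sequence of its $y$-translates converges to a $y$-independent solution $H_\infty$. By the maximum principle, $\max_\Sigma d(H,H_\infty)$ is convex in $y$. It is bounded for large $y$ and tends to zero along a sequence, so it tends to zero. Lemma 2 makes the convergence smooth. $\square$

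## 7. Proof of Theorem C

Fix an invariant form $(\cdot,\cdot)$, and use it to identify the dual Cartan subalgebras. The Gaudin algebra $\mathcal A$ is a commutative algebra acting on $V$ and preserving its weight spaces. It contains the Hamiltonians
$$\mathcal H_k=\sum_{l\ne k}\frac{\Omega_{kl}}{z_k-z_l}-c^{(k)},$$
where $\Omega$ is the Casimir tensor. We use the following results of Feigin, Frenkel and Rybnikov [FFR, §§2–3], which build on [FFT]. They hold for regular $c$.

* The coefficients of the canonical form $\theta$ correspond to generators of $\mathcal A$, which depend continuously on $c$. In particular, $\mathcal H_k$ corresponds to $\operatorname{Res}_{z_k}\frac12(\theta,\theta)$.
* This identifies the joint eigenvalues of $\mathcal A$ on $V$ with the opers of §1.3 that have charges $\lambda_k$ and leading term $c$.
* The spectrum is simple for real parameters and for generic parameters.

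By Theorems A and B, it remains to show that an eigenvalue on $V[\nu]$ gives an oper with $\mu=\nu$. By Proposition 6, $\theta(z)$ is conjugate to $c-\mu/z+O(z^{-2})$. The residues of $\frac12(\theta,\theta)$ at the knots therefore sum to $-(c,\mu)$. On the other hand, $\sum_k\mathcal H_k$ acts on $V[\nu]$ by $-(c,\nu)$. Both $\mu$ and $\nu$ lie in the coweight lattice. So $\mu=\nu$ for all $c$ outside a countable union of hyperplanes.

For an invariant polynomial $P$, the coefficient of $1/z$ in $P(\theta(z))$ is $-dP_c(\mu)$. For regular $c$ these numbers determine $\mu$. Thus the components of $\mu$ are eigenvalues of elements of $\mathcal A$ that depend continuously on $c$. The equality $\mu=\nu$ therefore extends to all regular $c$.

For $c=0$, the opers have a regular singularity at infinity by §4. Rybnikov [R] identifies these opers with the joint eigenvalues of $\mathcal A$ on the space of highest weight vectors in $V$. This spectrum is simple for real and for generic $z_k$. $\square$

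**The Bethe equations.** Let $G=SO(3)$, $n_k=\alpha(\lambda_k)$ and $\alpha(c)=2c_0\neq0$. By Proposition 6, the developing map of the oper is $e^{-2c_0z}P/Q$, where $P,Q$ are coprime monic polynomials with
$$P'Q-PQ'-2c_0PQ=-2c_0\prod_k(z-z_k)^{n_k}.$$
The magnetic charge is given by $\alpha(\mu)=\sum n_k-2\deg Q$. Suppose the roots $x_i$ of $Q$ avoid the knots. Then they are simple, and $P$ exists exactly when $e^{-2c_0z}Q^{-2}\prod(z-z_k)^{n_k}$ has no residues. This condition reads
$$\sum_k\frac{n_k/2}{x_i-z_k}=c_0+\sum_{j\ne i}\frac1{x_i-x_j}.$$
These are the Bethe equations of [GW]. Each unordered solution gives exactly one solution of (1). For $n$ knots of minimal charge and generic parameters, (1) has exactly $2^n$ solutions, of which $\binom nq$ have $\deg Q=q$.

## 8. Proof of Theorem D

**Existence.** The metric $K$ of Proposition 7 is $T$-valued for large $y$. Multiply it there by $e^{2ym}$, cutting off in $y$. This changes $\tau_K$ by a bounded term supported in a slab. The same barrier gives a solution $H=Ke^s$ with $s$ bounded.

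The new $K$ is compatible everywhere, so the distances in the compatibility argument of §5.3 are bounded, and $H$ is compatible. Conditions (N) and (K), and the estimates (11), follow as before. Formula (3) acquires the factor $e^{\alpha(m)y}$.

By (11), $[e^s,\bar c]\to0$. Since $c$ is regular, $m^{*H}-m\to0$. The family $e^{-tm}H(z,y+t)e^{-tm}$ shows that $|J_y-m-m^{*H}|$ is subharmonic. Its means over $Q$ tend to zero by (10), so $i\psi-m\to0$.

In any limit of translates with $y\to\infty$, the fields $\Phi$, $\Phi^*$ and $\psi$ commute and are $\mathcal D$-parallel. They are therefore $\nabla$-parallel. With Lemma 2, this proves (∞$_{c,m}$).

**Uniqueness.** Let $H$ satisfy (N), (K) and (∞$_{c,m}$). Choose $v\in\mathbb C$ with $\operatorname{Re}\alpha(vc)\ne0$ for every root $\alpha$. Along a horizontal line in the direction $v$, at large height, choose a unitary frame in which the nearest point to $(\Phi,i\psi)$ on the orbit is $(c,m)$.

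Since $\nabla\phi$ and $\nabla\psi$ are small, the connection $\nabla$ along the line is nearly $\mathfrak t$-valued. Gauge away its $\mathfrak t$-part. Then
$$\mathcal D_v=\partial_t+\cos^2\!\beta\;vc+\sin^2\!\beta\;\bar v\bar c+o(1),$$
where $o(1)$ is uniform as $y\to\infty$.

Parallel transport along the line acts on the orbit $G_{\mathbb C}\cdot c$. Without the error term, $c$ is a hyperbolic equilibrium. By the standard perturbation theorem for such equilibria, exactly one parallel section $\hat c$ stays in a fixed small neighbourhood of $c$ along the whole line, and $\hat c=c+o(1)$.

Transport $\hat c$ to a nearby parallel line. By flatness, the result is parallel along that line, and it is still close to $c$. Uniqueness shows that it is again $\hat c$. So $\hat c$ is a flat section for large $y$, and it extends to $X$.

Choose a flat frame in which $\hat c=c$. In this frame, $H$ is within $o(1)$ of a $T$-valued metric, and
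$$d\log|e_\alpha|_H=-\operatorname{Re}(\alpha(c)\,dz)+\alpha(m)\,dy+o(1). \tag{12}$$
On each horizontal slice, for large $|z|$, the metric $H$ is at bounded distance from $u^*u$. This follows from Proposition 5 and the bounds on $\psi$. Applying (12) on higher and higher slices gives
$$\log|u(z)e_\alpha|=-\operatorname{Re}(\alpha(c)z)+o(|z|).$$
So $e_\alpha\in\mathfrak g_{\alpha(c)}$, in the notation of §4. Thus $\hat c$ is the grading element of Proposition 6. In particular, the oper has leading term $c$, and $\hat c$ depends only on the oper.

If $H'$ is another solution with the same oper, it satisfies (12) in the same flat frame. Integrating in $y$ gives $\sup_{\mathbb C}d(H,H')=o(y)$. The behaviour for $y\le1$ is as in §3, so Lemma 4 gives $H=H'$. $\square$
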